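# Rigidity of coarse embeddings and regular maps in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rank of symmetric spaces and Euclidean buildings is monotone under regular maps, even when the target is multiplied by a space of subexponential growth. This answers questions of Bensaid and of Hume–Mackay–Tessera. In equal rank at least two, under the root-system hypothesis of Fisher–Whyte, we prove that every regular map is a quasi-isometric embedding. The same holds for maps defined on lattices in simple Lie groups, uniform or not. For example, for $n\ge3$, every injective Lipschitz map $SL_n(\mathbb Z)\to SL_n(\mathbb Z)$ is at bounded distance from an isomorphism between finite-index subgroups.

## 1. Introduction

A map $f$ is *coarsely Lipschitz* if $d(fx,fx')\le L\,d(x,x')+L$ for some $L$. It is *regular* [BST] if, in addition, the preimage of each unit ball is covered by a bounded number of unit balls. Coarse embeddings of the spaces below are regular, and so are injective Lipschitz maps between finitely generated groups. A regular map may distort distances badly and may fold, as $n\mapsto|n|$ does.

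A *model space* is a finite product of symmetric spaces of noncompact type and thick discrete Euclidean buildings with cocompact affine Weyl group. We assume that the number of alcoves on a panel is finite and depends only on the type of the panel. Regular trees and Bruhat–Tits buildings over local fields are examples, but the buildings need not have any automorphisms.

The root hyperplanes in a maximal flat form the *Weyl pattern*. For model spaces $X,Y$ of equal rank, a *pattern embedding* is a linear isomorphism between their flats that takes each root hyperplane of $X$ to a root hyperplane of $Y$. Fisher and Whyte introduced the following condition.

> **(C)** Every pattern embedding from $X$ to $Y$ is a similarity.

For irreducible $X$ of rank at least two, (C) holds if $Y$ has the same Weyl group as $X$, or if $Y$ has type $A$, $D$ or $E$ (Lemma 6).

Throughout, $Z$ is a space of *subexponential growth*: its $R$-balls are covered by $e^{o(R)}$ unit balls, uniformly in the centre. Examples are a point and $\mathbb R^d$.

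### Previous results

* Bensaid [Be], following a strategy of Gromov, proved that a coarse embedding $X\to Y$ of model spaces forces $\operatorname{rank}X\le\operatorname{rank}Y$. He also treated cocompact CAT(0) spaces and mapping class groups as targets. For coarse embeddings $X\to Y\times\mathbb R^d$ he obtained $\operatorname{rank}X\le\operatorname{rank}Y+1$, and asked whether the $+1$ can be removed [Be, Question 6.2].
* Hume, Mackay and Tessera [HMT] obtained obstructions to regular maps $X\to Y\times Z$ in terms of dimension minus rank. They list monotonicity of rank under regular maps as open, even for $T_3\times T_3\times T_3\to\mathbb H^3\times\mathbb H^3$. Their Problem 1.1 asks to show that a factor $Z$ creates no new embeddings.
* In equal rank $\ge2$, Fisher and Whyte [FW, Theorem 1.8], extending Kleiner–Leeb [KL], proved that a *quasi-isometric* embedding between irreducible spaces yields a pattern embedding. Under (C), they showed that it is at bounded distance from a totally geodesic embedding. Fisher and Nguyen [FN], extending Eskin [Es], treated *quasi-isometric* embeddings of nonuniform lattices.

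Related recent work concerns coarse embeddings of products of trees [HS] and maps with polynomially controlled fibres into hyperbolic spaces [Gn]. I know of no earlier version of the rigidity theorems of [FW, FN] without a linear lower bound on distances.

### New results

Call a coarsely Lipschitz map $f:X\to Y$ **thin** if there is a nondecreasing function $\sigma(R)=e^{o(R)}$ with the following property. For every unit ball $B\subset Y$ and every $R$-ball $B'\subset X$, the set $f^{-1}(B)\cap B'$ is covered by $\sigma(R)$ unit balls.

Regular maps are thin. So is the $Y$-component of a regular map $X\to Y\times Z$, since the $Z$-component sends $R$-balls into $(LR+L)$-balls.

**Theorem A.** *Let $X$ be a model space of rank $k$. Let $Y$ be a metric space whose $R$-balls are covered by $e^{\theta(R+1)}$ unit balls, for some $\theta>0$. If there is a thin map $X\to Y$, then some asymptotic cone of $Y$ contains a bi-Lipschitz Euclidean $k$-ball.*

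*In particular, $\operatorname{rank}X\le\operatorname{rank}Y$ if $Y$ is a model space, a proper cocompact CAT(0) space, or a mapping class group.*

Here the rank is the maximal dimension of a flat, or of a quasiflat for mapping class groups. Theorem A answers Bensaid's question and the rank question of [HMT]. For instance, there is no regular map $T_3^3\to\mathbb H^p\times\mathbb H^q\times Z$.

The main result is the following.

**Theorem B.** *Let $f:X\to Y$ be a thin map between model spaces of the same rank $k\ge2$.*

1. *There is a pattern embedding from $X$ to $Y$.*
2. *If $X$ is irreducible and (C) holds, then $f$ is a quasi-isometric embedding.*

**Theorem C.** *Let $\Gamma$ be a lattice, with a word metric, in a connected simple Lie group with finite centre and real rank at least two. Let $X$ be the associated symmetric space and $Y$ a model space. Then Theorems A and B also hold for thin maps $\Gamma\to Y$.*

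Thus neither $SL_3(\mathbb R)/SO(3)$ nor $SL_3(\mathbb Z)$ maps regularly to $\mathbb H^p\times\mathbb H^q\times Z$: three lines do not embed in two.

**Corollary D.**

1. *Let $X,Y$ be irreducible model spaces of equal rank $\ge2$ satisfying (C). The $Y$-component of every regular map $X\to Y\times Z$ is at bounded distance from a totally geodesic embedding.*
2. *For $\Gamma$ as in Theorem C, every regular map $\Gamma\to\Gamma$ is a quasi-isometry. If $\Gamma$ is nonuniform, the map is at bounded distance from an isomorphism between finite-index subgroups.*
3. *For $n\ge3$, every regular map $SL_n(\mathbb Z)\to SL_n(\mathbb Z[i])$ is at bounded distance from a homomorphism defined on a finite-index subgroup.*

Part 1 solves Problem 1.1 of [HMT] for these pairs and classifies the maps. Part 2 shows that these lattices are coarsely co-Hopf in the sense of [KaL], which concerns all coarse embeddings. The statement for quasi-isometric embeddings is in [FN].

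Condition (C) cannot be dropped from part 1, because of the exotic embeddings from type $A_n$ to type $C_n$ in [FW]. We do not decide whether Theorem B(2) holds for the irreducible pairs that fail (C).

### Method

The starting point is the idea behind the hyperbolic dimension of Buyalo and Schroeder [BS]. They treat sets of slow growth as small, which makes Euclidean factors invisible. In a hyperbolic space such a set casts an exponentially small shadow on the space of geodesic rays. After discarding these shadows and rescaling, they apply topological dimension theory.

We replace rays by maximal flats. Lemma 1 is a shadow estimate for a random flat through two prescribed points $x,x'$. It shows that, after rescaling, a thin map is injective on a large connected region of this flat. The closure of the region contains $x$ and $x'$. In equal rank, top-dimensional homology forces the map to be a similarity on the region. Hence the map cannot collapse $x$ and $x'$.

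## 2. A shadow estimate for flats

Let $X$ be a model space of rank $k$. Let $E$ be its model flat, with root system $\Phi\subset E^*$. Fix an open Weyl chamber $\mathfrak c\subset E$, which defines the positive roots. A *half-space* means a set $H=\{\alpha\le s\}$ with $\alpha\in\Phi$ and $s\in\mathbb R$. Balls are closed unless stated otherwise. The letter $C$ denotes constants depending only on $X$, and in Section 3 on $\Gamma$.

*Charts* are the following isometric embeddings $E\to X$.

* For a symmetric space with $G=\operatorname{Isom}_0(X)$ and base point $o$, $E$ is a Cartan subspace. The charts are $\varphi_g(v)=g\exp(v)o$ for $g\in G$.
* For a building, $E$ is the Coxeter complex with origin at a special vertex. The charts are the type-preserving isomorphisms onto apartments.
* For a product, the charts are products of charts.

For any $x,x'\in X$ there are a chart $\varphi_0$ and $b\in\overline{\mathfrak c}$ with $d(\varphi_0(0),x)\le C$ and $\varphi_0(b)=x'$. In a symmetric space we take $\varphi_0(0)=x$.

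For a Borel set $\mathcal R\subset X\times X$, let $w(\mathcal R)$ be the least $M$ such that, for every unit ball $B$, the set
$$\mathcal R[B]=\{x':(x,x')\in\mathcal R\text{ for some }x\in B\}$$
is covered by $M$ unit balls.

**Lemma 1.** *There are $C,\kappa>0$ with the following property. Let $\varphi_0$ be a chart, $b\in E$, $Q\subset E$ a bounded set, and $\mathcal H$ a finite family of half-spaces. Then there are random charts $\varphi$ and $\varphi^H$ ($H\in\mathcal H$), on a common probability space, such that for all $H\in\mathcal H$, all $u,v\in Q$ and all Borel $\mathcal R$:*

* *(a) $\varphi$ is $C$-close to $\varphi_0$ at $0$ and at $b$, and $\varphi^H$ is $C$-close to $\varphi$ on $H\cap Q$;*
* *(b) $\mathbb P[(\varphi(u),\varphi^H(v))\in\mathcal R]\le C\,w(\mathcal R)\,e^{-\kappa d(v,H)}$;*
* *(c) if $0,b,u\in H$, then $\mathbb P[(\varphi(u),\varphi(v))\in\mathcal R]\le C\,w(\mathcal R)\,e^{-\kappa d(v,H)}$.*

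*Proof.* **Symmetric spaces.** Put
$$\Omega_R=\{g\in G: d(\varphi_g(0),\varphi_0(0))\le R,\ d(\varphi_g(b),\varphi_0(b))\le R\}.$$
This set is compact with nonempty interior. Its Haar measure satisfies $|\Omega_R|\le C_R|\Omega_1|$, with $C_R$ independent of $\varphi_0$ and $b$. To see this, cover the $R$-balls about $\varphi_0(0)$ and $\varphi_0(b)$ by boundedly many balls of radius $1/2$. Sort the elements $g$ by the pair of small balls containing $\varphi_g(0)$ and $\varphi_g(b)$. Each class lies in a left translate of $\Omega_1$.

Choose $g$ uniformly in $\Omega_1$ and set $\varphi=\varphi_g$. Let $\nu$ be any probability measure on elements of $G$ that move both $o$ and $\exp(b)o$ by at most $R$. Then, for every Borel set $\mathcal E\subset G$,
$$\mathbb P[g\in\mathcal E]\le C_{R+1}\sup_{g'\in\Omega_{R+1}}\nu\{m:g'm\in\mathcal E\}.\tag{1}$$
Indeed, $G$ is unimodular, so $|\mathcal E\cap\Omega_1|=\int_G\nu\{m:g'm\in\mathcal E\cap\Omega_1\}\,dg'$. The integrand vanishes outside $\Omega_{R+1}$.

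For each root $\alpha$, fix $0\ne Z_\alpha\in\mathfrak g_{-\alpha}$ with $d(\exp(tZ_\alpha)o,o)\le1$ for $|t|\le1$. For $H=\{\alpha\le s\}$ put
$$n_\tau=\exp(\tau e^{-s}Z_\alpha),\qquad \varphi^H=\varphi_{gn_\tau},$$
where $\tau$ is uniform in $[0,1]$ and independent of $g$. We have
$$\exp(-v)\,n_\tau\exp(v)=\exp(\tau e^{\alpha(v)-s}Z_\alpha).\tag{2}$$
So $n_\tau$ moves $\exp(v)o$ by at most $1$ when $v\in H$. This gives (a).

The map $t\mapsto\exp(tZ_\alpha)o$ is proper. By (2), for any $g'\in G$, the set of $\tau$ for which $\varphi_{g'n_\tau}(v)$ lies in a given unit ball therefore has measure at most $Ce^{-\kappa d(v,H)}$. Conditioning on $g$ gives (b).

For (c), apply (1) with $\nu$ the law of $n_\tau$, which is allowed because $0,b\in H$. Since $u\in H$, the point $\varphi_{g'n_\tau}(u)$ stays in the unit ball $B$ about $\varphi_{g'}(u)$. The event in (c) thus forces $\varphi_{g'n_\tau}(v)\in\mathcal R[B]$, and the same estimate applies.

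**Buildings.** An *embedding* of a set of alcoves of $E$ is a map into $X$ preserving Weyl distance. Every embedding extends to a chart [AB, Theorem 5.73]. Its extension to the convex hull is unique, because a minimal gallery is determined by its type and endpoints. A wall *cuts* a set of alcoves if the set has alcoves on both sides.

Let $P\subset P'$ be finite nonempty convex sets of alcoves. We claim that all embeddings of $P$ have the same number of extensions to $P'$. Moreover, this number is at least $2^m$, where $m$ is the number of walls cutting $P'$ but not $P$.

To prove the claim, choose $c\in P'\setminus P$ adjacent to some $c_0\in P$ across a wall $M$. By convexity, $M$ does not cut $P$. An embedding of $P$ therefore extends to $c$ by choosing any of the $q\ge2$ other alcoves on the relevant panel of the image of $c_0$. It then extends uniquely to the convex hull of $P\cup\{c\}$. The only wall cutting this hull but not $P$ is $M$. The claim follows by induction.

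Let $P_0$ be the convex hull of an alcove containing $0$ and an alcove containing $b$. Choose a finite convex set $P_1\supset P_0$ that covers $Q$ and has an alcove in each $H\in\mathcal H$. Let $P_H$ be the part of $P_1$ in the smallest half-apartment that contains all alcoves meeting $H$.

Choose $\varphi$ uniformly among the embeddings of $P_1$ that agree with $\varphi_0$ on $P_0$. Then choose $\varphi^H$ uniformly among those that agree with $\varphi$ on $P_H$. Extend both to charts. Property (a) is clear.

Let $c\in P_1$ contain $v$. Apply the claim to $P_H\subset\operatorname{conv}(P_H\cup\{c\})\subset P_1$. Given $\varphi$, the alcove $\varphi^H(c)$ is uniformly distributed on at least $2^m$ alcoves. Counting walls parallel to $\partial H$ gives $m\ge d(v,H)/C-C$. A unit ball meets boundedly many alcoves, so (b) follows.

If $0,b,u\in H$, then $P_0\subset P_H$. Hence $\varphi^H$ has the same law as $\varphi$, and $\varphi^H(u)=\varphi(u)$. So (c) follows from (b).

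**Products.** Make independent choices in the factors. A half-space involves only one factor, and $\varphi^H$ changes only that component. The estimates follow by conditioning on the other components. ∎

## 3. Random flats stay near a lattice

This section is needed only for Theorem C. Let $G=\operatorname{Isom}_0(X)$ be simple of rank at least two, and let $\Gamma<G$ be a nonuniform lattice. Let $\mu$ be the invariant probability measure on $\Gamma\backslash G$. The *depth* of $g$ is $d(go,\Gamma o)$. It is a function on $\Gamma\backslash G$, and $\mu(\text{depth}>R)\to0$ as $R\to\infty$.

We use exponential mixing [KM, §3]. There are $\delta>0$ and an $L^2$-Sobolev norm $\mathcal S$ such that, for smooth $\Psi,\chi$ and all $a\in G$,
$$\Big|\int\Psi(y)\chi(ya)\,d\mu-\int\Psi\,d\mu\int\chi\,d\mu\Big|\le Ce^{-\delta d(ao,o)}\mathcal S(\Psi)\mathcal S(\chi).\tag{3}$$

**Lemma 2.** *There are $K>0$ and a function $\varepsilon(R)\to0$, depending only on $X$ and $\Gamma$, with the following property. Suppose that $b\in\overline{\mathfrak c}$ and $\varphi_0(0),\varphi_0(b)\in\Gamma o$. Then the random charts constructed above satisfy:*

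* *(a) If $v\in(-\mathfrak c)\cup(b+\mathfrak c)$, then $\mathbb P[d(\varphi(v),\Gamma o)>R]\le\varepsilon(R)$. The same holds for $\varphi^H(v)$ if also $0,b\in H$ and $v\notin H$.*
* *(b) If $|v|\ge K(|b|+1)$, then both probabilities are at most $\varepsilon(R)+Ke^{-|b|}$, for every $H$.*

*Proof.* (a) We use Margulis's thickening argument. Let $v=b+v'$ with $v'\in\mathfrak c$. The other case follows by exchanging $0$ with $b$ and positive with negative roots.

Let $N$ be the unipotent group of the negative roots, and $P$ the opposite minimal parabolic subgroup. Fix compact identity neighbourhoods $O\subset N$ and $O'\subset P$.

The point in question has the form $g\exp(b)\,n'\exp(v')o$, with $n'$ in a fixed compact subset of $N$. For $\varphi(v)$ take $n'=1$. For $\varphi^H(v)$, condition on $\tau$ and use (2), noting that $\alpha$ is positive and $s\ge\alpha(b)$.

Let $\nu$ be the law of $\exp(b)n\exp(-b)$ for $n$ uniform in $O$. These elements move $o$ and $\exp(b)o$ by at most $C$. By (1), it suffices to bound the probability that $ynn'\exp(v')$ has depth greater than $R$, for each fixed $y$ of depth at most $C$.

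For $p\in O'$, the element $\exp(-v')p\exp(v')$ stays in a fixed compact set. So inserting $p$ before $\exp(v')$ changes the depth by at most $C$. Multiplication $N\times P\to G$ is a diffeomorphism onto an open set. Hence, for $(n,p)$ uniform in $O\times O'$, the law of $\Gamma ynn'p$ has density at most $C$ with respect to $\mu$. Right translation by $\exp(v')$ preserves $\mu$. The probability is thus at most $C\mu(\text{depth}>R-C)$.

(b) The point is $gao$, where $a=\exp(v)$ or $a=n_\tau\exp(v)$. We condition on $\tau$. The Iwasawa projections $X\to E$ are $1$-Lipschitz, so $d(ao,o)\ge|v|$.

Take $\eta=e^{-C(|b|+1)}$ so small that the $\eta$-ball about $1\in G$ moves $o$ and $\exp(b)o$ by at most $1$. Let $\nu$ be given by a rescaled smooth bump function on this ball. Every $g'\in\Omega_2$ has depth at most $2$. So the law of $\Gamma g'm$, for $m\sim\nu$, has a smooth density $\Psi$ with $\mathcal S(\Psi)\le C\eta^{-C}$.

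Convolving an indicator function with a fixed bump gives a smooth $\chi$ with $0\le\chi\le1$ and $\mathcal S(\chi)\le C$, equal to $1$ at depth $>R$ and to $0$ at depth $<R-C$. By (1) and (3), the probability is at most
$$C\mu(\text{depth}\ge R-C)+Ce^{C(|b|+1)-\delta|v|}.$$
Take $K$ large. ∎

## 4. Passing to the asymptotic cone

We treat all three theorems in one setting:

> $f:X\to Y$ is a coarsely Lipschitz Borel map whose restriction to $X_0$ is thin. Either $X_0=X$, or $X_0=\Gamma o$ with $\Gamma$ as in Section 3. The space $Y$ satisfies the growth bound of Theorem A.

Model spaces satisfy this growth bound. A thin map on $X$ can be made Borel by a bounded perturbation. Uniform lattices are quasi-isometric to $X$, so they need no separate treatment.

For a nonuniform lattice, the orbit map $\Gamma\to X$ is a quasi-isometric embedding [LMR]. A thin map on $\Gamma$ therefore gives a thin Lipschitz map on the uniformly discrete set $\Gamma o$. This extends to a Lipschitz map $X\to Y$, because $X$ has finite Nagata dimension and the model space $Y$ is a complete CAT(0) space [LS].

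For a unit vector $b\in\overline{\mathfrak c}$ and $\rho>\max_\Phi|\alpha|$, put
$$V_\infty=\{v:\alpha(v)>\rho\text{ for some }\alpha\in\Phi\},\qquad V=(-\mathfrak c)\cup(b+\mathfrak c)\cup V_\infty.$$
The set $V_\infty$ is the complement of a compact convex polytope. So $V$ is open, its closure contains $0$ and $b$, and it is connected if $k\ge2$.

Call a pair $(v,H)$ *admissible* if $v\in V_\infty$, or if $v\in V$ and $0,b\in H$.

**Proposition 3.** *Let $\rho$ be sufficiently large. Let $x_n,x_n'\in X_0$ with $r_n=d(x_n,x_n')\to\infty$. After passing to a subsequence, there are a unit vector $b\in\overline{\mathfrak c}$, a constant $c>0$, and Lipschitz maps*
$$h,\ h^H:E\to Y_\omega=\lim\nolimits_\omega\,(Y,d/r_n,f(x_n)),$$
*with one map $h^H$ for each half-space $H$, such that:*

* *(i) $h(0)=[f(x_n)]$, $h(b)=[f(x_n')]$, and $h^H=h$ on $H$;*
* *(ii) $d(h(u),h^H(v))\ge c\,d(v,H)$ for all $u\in E$ and all admissible $(v,H)$;*
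* *(iii) $d(h(u),h(v))\ge c\,d(v,H)$ whenever $0,b,u\in H$ and $v\in V$.*

*Proof.* Choose charts $\varphi_{0,n}$ and points $b_n\in\overline{\mathfrak c}$ for the pairs $x_n,x_n'$ as in Section 2. Pass to a subsequence so that $b_n/r_n\to b$. Enumerate a countable dense set $\mathcal D\subset E$. Enumerate the half-spaces $\{\alpha\le s\}$ with $s$ rational as $H_1,H_2,\dots$.

Apply Lemma 1 to $\varphi_{0,n}$, $b_n$, the ball of radius $nr_n$ about $0$, and the half-spaces $r_nH_1,\dots,r_nH_n$. Write
$$\psi_n(v)=\varphi_n(r_nv),\qquad\psi_n^H(v)=\varphi_n^{r_nH}(r_nv),\qquad c=\kappa/2\theta.$$

Fix $u,v\in\mathcal D$ and a rational $H$ with $t=d(v,H)>0$. We claim that the following events have probability tending to $0$:

1. $d(f\psi_n(u),f\psi_n^H(v))\le ctr_n$, provided that $v\in V_\infty$, or that $v\in V$ and $0,b\in\operatorname{int}H$;
2. $d(f\psi_n(u),f\psi_n(v))\le ctr_n$, provided that $v\in V$ and $0,b,u\in\operatorname{int}H$.

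By Lemma 1(a), the two points of $X$ in each event are at distance at most $K'r_n$, with $K'$ independent of $n$. With probability tending to $1$, the second point is within $\sqrt{r_n}$ of $X_0$. This is trivial if $X_0=X$. Otherwise it follows from Lemma 2, since $\rho$ is large and $b_n/r_n\to b$.

It remains to bound the probability that the pair lies in
$$\mathcal R_n=\{(x,x'):d(x,x')\le K'r_n,\ d(x',X_0)\le\sqrt{r_n},\ d(fx,fx')\le ctr_n\}.$$
If $B$ is the unit ball about $x$, then for large $n$ the set $\mathcal R_n[B]$ lies in the $\sqrt{r_n}$-neighbourhood of
$$\{p\in X_0:d(x,p)\le(K'+1)r_n,\ d(fx,fp)\le ctr_n+o(r_n)\}.$$
Thinness and the growth bounds on $X$ and $Y$ give $\log w(\mathcal R_n)\le\theta ctr_n+o(r_n)$. By Lemma 1(b) or (c), the probability is at most $e^{-\kappa tr_n/2+o(r_n)}$. This proves the claim.

Let $j(n)\le n$ tend to infinity slowly enough. Then for large $n$ there is an outcome that avoids all these events for the first $j(n)$ points and the first $j(n)$ half-spaces. Fix such outcomes and put $h(v)=[f\psi_n(v)]$.

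For arbitrary $H=\{\alpha\le s\}$, choose $H^{(n)}=\{\alpha\le s_n\}$ among $H_1,\dots,H_{j(n)}$ with $s_n>s$ and $s_n\to s$. Put $h^H(v)=[f\psi_n^{H^{(n)}}(v)]$.

These maps are Lipschitz, and Lemma 1(a) gives (i). Since $H\subset\operatorname{int}H^{(n)}$, the choice of outcomes gives (ii) and (iii) for $u,v\in\mathcal D$. They follow in general by continuity. ∎

For $z\in E$ put
$$\Phi_z=\{\alpha\in\Phi:\alpha(z)>\max(0,\alpha(b))\}.$$
Let $U$ be the open set of $z\in V$ for which $\Phi_z$ spans $E^*$. It contains $b+\mathfrak c$, where $\Phi_z$ consists of the positive roots. It also contains $-\mathfrak c$, where $\Phi_z$ consists of the negative roots.

**Lemma 4.** *If $z\in U$, then $h$ is bi-Lipschitz near $z$, and $h^{-1}(h(z))=\{z\}$.*

*Proof.* Let $u,v$ be close to $z$. Since $\Phi_z$ spans, some $\alpha\in\Phi_z$ satisfies $|\alpha(v-u)|\ge c_1|v-u|$, with $c_1>0$ independent of $u,v$. We may assume $\alpha(v)\ge\alpha(u)$. The half-space $\{\alpha\le\alpha(u)\}$ contains $0,b,u$. So (iii) gives the lower Lipschitz bound.

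Now let $u\ne z$ be any point of $E$. If $\alpha(u)<\alpha(z)$ for some $\alpha\in\Phi_z$, then some half-space contains $0,b,u$ but not $z$. By (iii), $h(u)\ne h(z)$.

Otherwise $\alpha(u)\ge\alpha(z)$ for all $\alpha\in\Phi_z$, with strict inequality for some $\alpha$. The point $z$ lies in $-\mathfrak c$, in $b+\mathfrak c$, or in a set $\{\beta>\rho\}$. In each case that set is defined by lower bounds on roots in $\Phi_z$, so it contains $u$ too. Thus $u\in V$. Apply (iii) with $H=\{\alpha\le\alpha(z)\}$ and the roles of the two points exchanged. ∎

**Proof of Theorem A, including the lattice case.** Apply Proposition 3 to any sequence with $r_n\to\infty$. Lemma 4 gives a bi-Lipschitz $k$-ball in $Y_\omega$.

Compact subsets of asymptotic cones of $Y$ have topological dimension at most $\operatorname{rank}Y$ for model spaces [KL, Kl], for proper cocompact CAT(0) spaces [Kl], and for mapping class groups [BM]. Hence $k\le\operatorname{rank}Y$. ∎

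## 5. Equal rank: walls go to walls

From now on $Y$ is a model space of rank $k\ge2$, with Weyl group $W'$. We use the following results of Kleiner and Leeb.

**(KL1)** [KL, §§4–5] The cone $Y_\omega$ is a complete CAT(0) Euclidean building of rank $k$ with Weyl group $W'$. Its spaces of directions $\Sigma_y$ and its Tits boundary are spherical buildings of type $W'$. Two Weyl sectors with tip $y$ have germs in a common apartment. A finite union of sectors with tip $y$ is, near $y$, isometric to the Euclidean cone over the corresponding union of chambers of $\Sigma_y$. The lines parallel to a regular line fill out a single apartment.

**(KL2)** [KL, §6.2] Let $D$ be a closed $k$-ball and $g:D\to Y_\omega$ a continuous map. Define
$$\operatorname{supp}g=\{y\notin g(\partial D):g_*[D]\ne0\text{ in }H_k(Y_\omega,Y_\omega\setminus\{y\})\}\subset g(D).$$
Near each of its points $y$, the support coincides with a finite union of Weyl sectors with tip $y$. If $g$ is injective, then $\operatorname{supp}g=g(\operatorname{int}D)$.

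Let $z\in U$ and $y=h(z)$. Let $D\subset U$ be a ball about $z$ on which $h$ is bi-Lipschitz. By (KL1) and (KL2), near $y$ the set $h(D)$ is the cone over a finite nonempty union $\Delta_z$ of chambers of $\Sigma_y$. This cone is a $k$-manifold, so every panel of $\Delta_z$ lies in exactly two of its chambers.

Following [FW], call a point of $U$ *flat* if $h$ maps one of its neighbourhoods into an apartment. Points mapping into the cone over an open chamber or an open panel of $\Delta_z$, close to the tip, are flat by (KL1). Since $h$ is locally bi-Lipschitz, we obtain:
$$\text{the non-flat points form a closed subset of }U\text{ of Hausdorff dimension}\le k-2.\tag{4}$$

**Lemma 5.** *If $h$ is differentiable at a flat point $z\in U$, then $Dh(z)$ is a pattern embedding.*

*Proof.* The derivative is invertible by Lemma 4. Fix $\alpha\in\Phi$. One of the two half-spaces $H$ bounded by $z+\ker\alpha$ makes $(z,H)$ admissible. Indeed, either $z\in V_\infty$, or one of $\pm\alpha$ lies in $\Phi_z$.

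Choose a ball $D$ about $z$ so small that $(v,H)$ is admissible for all $v\in D$, and that $h$ embeds $D$ in an apartment $A$. By invariance of domain, $h(D)$ is a neighbourhood of $y=h(z)$ in $A$.

Put $g=h^H|_D$. By (i), $g=h$ on $D\cap H$. By (ii), $g(D\setminus H)$ is disjoint from $h(E)$. Hence $y\notin g(\partial D)$, and $g(D)$ misses $h(D\setminus H)$.

If $v\in\operatorname{int}(D\cap H)$, then $g^{-1}(h(v))=\{v\}$ and $g=h$ near $v$. By excision, $g$ and $h|_D$ define the same local homology class at $h(v)$. It is nonzero by (KL2). Therefore, near $y$,
$$h(\operatorname{int}(D\cap H))\subset A\cap\operatorname{supp}g\subset h(D\cap H).$$
The support is closed away from $g(\partial D)$, so it contains $y$. Near $y$, the frontier of $A\cap\operatorname{supp}g$ in $A$ is $h(D\cap\partial H)$.

By (KL1) and (KL2), near $y$ the set $A\cap\operatorname{supp}g$ is a union of faces of Weyl sectors of $A$ with tip $y$. Its frontier thus lies in the union of the walls through $y$. Differentiating, we find that $Dh(z)(\ker\alpha)$ lies in the finite union of the root hyperplanes of $Y$. So it is one of them. ∎

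By (4) and Rademacher's theorem, such points $z$ exist. This proves Theorem B(1), including the lattice case.

We also need the following linear algebra. See [FW] for a classification of pattern embeddings.

**Lemma 6.** *Let $\Phi$ be irreducible of rank $k\ge2$.*

1. *For every $e\in E\setminus\{0\}$, the roots with $\alpha(e)>0$ span $E^*$.*
2. *Up to positive scalars, there are finitely many pattern embeddings from $X$ to $Y$.*
3. *Condition (C) holds if $Y$ has the same Weyl group as $X$, or has type $A$, $D$ or $E$.*

*Proof.* (1) Let $F$ be the span of the roots not vanishing at $e$. Suppose $\beta(e)=0$, and $\beta$ is not orthogonal to some root $\alpha$ with $\alpha(e)\ne0$. Then $\alpha$ and its reflection $s_\beta\alpha$ both lie in $F$, so $\beta\in F$. Thus every root lies in $F$ or in $F^\perp$. By irreducibility, $F=E^*$.

(2) It suffices to show that a linear map of $E^*$ with every root as an eigenvector is scalar. If $\alpha,\beta$ are neither orthogonal nor proportional, one of $\alpha\pm\beta$ is a root, so their eigenvalues agree. Irreducibility finishes the proof.

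(3) Suppose the Weyl groups agree, and identify the two patterns isometrically. By (2), the pattern automorphisms of determinant $\pm1$ form a finite group, and it contains the Weyl group. This finite group preserves an inner product, which must be a multiple of the given one.

Suppose $Y$ has type $A$, $D$ or $E$. The inverse transpose $T$ of a pattern embedding satisfies $T\alpha=c_\alpha\alpha'$, where $c_\alpha>0$ and $\alpha'$ is a root of $Y$. A plane contains at most three root lines of $Y$, so $\Phi$ is simply laced too.

If $\alpha,\beta,\alpha+\beta$ are roots, then $(\alpha+\beta)'=\pm\alpha'\pm\beta'$, so $c_\alpha=c_\beta$. By irreducibility, the quadratic form $|T\cdot|^2$ is constant on $\Phi$. The sum of the simple roots along any path in the Dynkin diagram is a root. By induction on the length of the path, a quadratic form is therefore determined by its values on $\Phi$. Hence $T$ is a similarity. ∎

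## 6. Equal rank: no distortion

We now prove Theorem B(2), including the lattice case. Assume that $X$ is irreducible and (C) holds.

By Lemma 6(1) and compactness, there is $\delta_0>0$ such that for every $z\ne0$ the roots with $\alpha(z)>\delta_0|z|$ span $E^*$. Taking $\rho$ large, we may therefore assume that $U=V$.

Suppose that $f|_{X_0}$ is not a quasi-isometric embedding. Then there are $x_n,x_n'\in X_0$ with $r_n=d(x_n,x_n')\to\infty$ and $d(fx_n,fx_n')/r_n\to0$. Proposition 3 gives a map $h$ with
$$h(0)=h(b).\tag{5}$$
We show that $h|_V$ is the restriction of a similarity onto an apartment. This contradicts (5), since $0,b\in\overline V$.

**Step 1: $h$ is a local similarity of constant ratio on the flat points.** This step follows [FW].

Near a flat point, $h$ is a bi-Lipschitz homeomorphism between open subsets of $\mathbb R^k$. By Lemma 5 and (C), its derivative is a similarity almost everywhere. So it is $1$-quasiconformal, and hence smooth, by [Ge] for $k\ge3$ and Weyl's lemma for $k=2$.

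By Lemma 6(2) and continuity, locally $Dh(x)=\lambda(x)J$ for a fixed linear isometry $J$. Equality of mixed partial derivatives gives $(\partial_j\lambda)Je_i=(\partial_i\lambda)Je_j$. Since $k\ge2$, the function $\lambda$ is locally constant.

By (4), the flat points form a connected subset of the connected open set $V$. So $\lambda$ is a positive constant. Rescale $Y_\omega$ so that $\lambda=1$.

**Step 2: $h$ is an isometric embedding near every $z\in V$.**

Let $y=h(z)$, and let $m$ be the number of chambers of $\Delta_z$. For small $t$, let $K_t$ be the union of the cones over its open chambers, truncated at radius $t$ and with the tip removed. The volume of $K_t$ is $m/|W'|$ times the volume of a Euclidean $t$-ball.

Each point of $K_t$ is joined to $y$ by a segment in $K_t\cup\{y\}$ of length at most $t$. The map $h^{-1}$ is continuous on this set and locally isometric on $K_t$. So $h^{-1}(K_t)$ lies in $B(z,t)$ and has the same volume as $K_t$. Hence $m\le|W'|$.

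Fix a chamber $c_0$ of $\Delta_z$. Let $\pi$ be the retraction of $\Sigma_y$, centred at $c_0$, onto an apartment containing $c_0$. The complex $\Delta_z$ is a mod $2$ cycle. Its image has coefficient $1$ at $c_0$, so the image is the fundamental cycle of the apartment. Since $m\le|W'|$, the map $\pi$ is a bijection from the chambers of $\Delta_z$ to those of the apartment.

Each chamber of $\Delta_z$ has exactly one neighbour in $\Delta_z$ across each panel. So this bijection is an isomorphism of chamber systems. It follows that $\Delta_z$ contains a chamber $c_1$ opposite $c_0$, and that each of its chambers lies on a minimal gallery from $c_0$ to $c_1$. Thus $\Delta_z$ is an apartment.

Therefore $h$ maps a neighbourhood of $z$ homeomorphically onto an isometric copy of an open Euclidean ball. It is locally isometric on a connected dense open subset, by (4) and Step 1. So it is an isometry there.

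**Step 3: outside a ball, $h$ is an isometry into one apartment.**

Local geodesics in a CAT(0) space are geodesics. By Step 2, $h$ is therefore isometric on every convex subset of $V$. Choose $R$ with $\{|z|>R\}\subset V$.

For a unit vector $e$, the path $t\mapsto h(z+te)$ is eventually a geodesic ray. Its endpoint $\xi(e)$ does not depend on $z$, because $h$ is Lipschitz. Any two directions are represented by rays with a common origin in a convex subset of $\{|z|>R\}$. Hence $\xi$ embeds $S^{k-1}$ isometrically in the Tits boundary.

For $|z|>R$, the directions $e$ for which $z+\mathbb Re$ misses $B(0,R)$ form a nonempty open set, since $k\ge2$. For such $e$, the set $h(z+\mathbb Re)$ is a geodesic line.

Take $z$ to be flat, and choose $e$ so that this line is regular. Let $A$ be the apartment containing it. Every point of $\xi(S^{k-1})$ lies on a geodesic of length $\pi$ between the antipodal regular points $\xi(\pm e)$. All such geodesics lie in $\partial A$. So $\xi$ is an isometry onto $\partial A$.

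Now let $z$ be any point with $|z|>R$. Choose $e$ so that $z+\mathbb Re$ misses $B(0,R)$ and $\xi(e)$ is regular. The line $h(z+\mathbb Re)$ has both endpoints in $\partial A$, so it is parallel to a regular line of $A$. By (KL1), it lies in $A$.

Thus $h$ maps the connected set $\{|z|>R\}$ into $A$, locally isometrically. It agrees there with an isometry $\iota:E\to A$.

**Step 4: $h=\iota$ on $V$.**

For a large ball $D$ about $0$, the maps $h|_D$ and $\iota|_D$ agree on $\partial D$. They are homotopic relative to $\partial D$, along geodesics. So they have the same support, which is $\iota(\operatorname{int}D)$ by (KL2). It follows that $A\subset h(E)$.

The set $V'=\{z\in V:h(z)\in A\}$ is nonempty and closed in $V$. We show that it is open. Let $z\in V'$, and let $O\subset V$ be an open ball about $z$ on which $h$ is isometric.

The set $h(E\setminus O)$ is closed, because $h=\iota$ outside a compact set. It misses $h(z)$ by Lemma 4. Since $A\subset h(E)$, some ball of $A$ about $h(z)$ lies in $h(O)$. Its preimage in $O$ is a Euclidean $k$-ball centred at $z$. So $V'$ is open.

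Since $V$ is connected, $V'=V$. The local isometry $h:V\to A$ agrees with $\iota$ on an open set, and hence on all of $V$. By continuity,
$$d(h(0),h(b))=d(\iota(0),\iota(b))=1.$$
This contradicts (5), and completes the proofs of Theorems B and C. ∎

**Proof of Corollary D.** In part 1, the $Y$-component is thin, so it is a quasi-isometric embedding by Theorem B. Under (C), such an embedding is at bounded distance from a totally geodesic one [FW, Theorem 1.8].

In parts 2 and 3, compose the map with an orbit map of the target lattice. The composition is regular, and (C) holds by Lemma 6. By Theorem C, the composition is a quasi-isometric embedding. Hence so is the original map.

For uniform $\Gamma$, apply part 1: a totally geodesic embedding of a symmetric space in itself is onto. For nonuniform $\Gamma$, every quasi-isometric self-embedding is at bounded distance from an isomorphism between finite-index subgroups [FN, Corollary 1.5]. Finally, for $n\ge 3$, every quasi-isometric embedding $SL_n(\mathbb Z)\to SL_n(\mathbb Z[i])$ is at bounded distance from a homomorphism on a finite-index subgroup [FN, Corollary 1.6]. ∎
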